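\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\ou}{\overline u}
\newcommand{\uu}{\underline u}
\newcommand{\ind}{\mathbf 1}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The anisotropic mean curvature flow]{The anisotropic mean curvature flow: Noncollapsing and partial regularity of mean convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
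We prove that a closed mean convex surface in $\R^3$ moving by anisotropic mean curvature remains noncollapsed through all of its singularities. The even elliptic integrand and the mobility are arbitrary. The arrival time of the flow is $C^{1,1}$ and is smooth away from its critical set, and the singular times form a set of dimension less than one. In particular, the evolving surface is smooth at almost every time.
\end{abstract}

\maketitle

\section{Introduction}
The mean curvature flow of mean convex hypersurfaces is well understood, even past its singularities. Evans--Spruck \cite{ES} and Chen--Giga--Goto \cite{CGG} defined the flow for all times by the level set method. White \cite{W1} proved that in $\R^{n+1}$ its singular set has parabolic dimension at most $n-1$, so that an evolving surface in $\R^3$ is smooth at almost every time. He later described the blowups \cite{W2}. Sheng--Wang \cite{SW} and Andrews \cite{An} showed that the flow is noncollapsed: at each point it has interior and exterior tangent balls of radius comparable to the inverse of the mean curvature. Haslhofer--Kleiner \cite{HK} rebuilt the theory on this property, and Colding--Minicozzi \cite{CM} refined the description of the singular set.

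Much less is known about the anisotropic flow
\begin{equation}\label{flow}
V=-\psi(\nu)H_F,
\end{equation}
the basic model for the motion of an interface in a crystal. Here $V$ is the velocity along the outer normal $\nu$, $H_F$ is the mean curvature associated with an elliptic integrand $F$, and $\psi>0$ is the mobility. Weak solutions are constructed in \cite{CGG,ATW}. For mean convex data, Chambolle--Novaga \cite{CN} proved that outward minimality is preserved and that the variational solution is unique. However, we are not aware of any regularity theorem for surfaces moving by \eqref{flow} past the first singular time. The arguments of White rest on a monotonicity formula, which even in the static case essentially characterizes the area \cite{Al}. The computation of Andrews uses the symmetries of the Euclidean norm. The recent progress on anisotropic varifolds, see \cite{DDL,DFT}, concerns the static problem.

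In this paper we prove partial regularity in $\R^3$, with no closeness to the isotropic case. Our first main result is the following:

\begin{Theorem}\label{t:partial}
Let $F$ be a smooth even elliptic integrand and $\psi$ a smooth mobility. Let $\Omega\subset\R^3$ be a bounded open set with smooth boundary on which $H_F>0$, and let $K_t$ be the level set flow \eqref{flow} starting from $\overline\Omega$. Then there is $\beta>0$ such that:
\begin{itemize}
\item[(a)] the singular set in spacetime is compact and has parabolic upper Minkowski dimension at most $2-\beta$;
\item[(b)] the set of singular times is compact and has upper Minkowski dimension at most $1-\beta/2$.
\end{itemize}
In particular, for almost every $t$, the set $\partial K_t$ is a smooth closed embedded surface or is empty.
\end{Theorem}

We deduce Theorem \ref{t:partial} from a second main result. It concerns the arrival time $u$, defined by $K_t=\{u\ge t\}$.

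\begin{Theorem}\label{t:noncoll}
Under the assumptions of Theorem \ref{t:partial}, $u\in C^{1,1}(\overline\Omega)$ and the singular points of the flow are exactly the critical points of $u$. Moreover, there are positive constants $C_j$ and $\alpha$ such that at every regular point $x$:
\begin{itemize}
\item[(a)] $|D^ju|\le C_j|Du|^{2-j}$ for every $j\ge2$;
\item[(b)] of the two open balls of radius $\alpha/H_F(x)$ tangent to $\partial K_{u(x)}$ at $x$, one lies in $K_{u(x)}$ and the other in its complement.
\end{itemize}
\end{Theorem}

Theorem \ref{t:noncoll} is the $3$-dimensional anisotropic analogue of the noncollapsing and curvature estimates of \cite{W2,SW,An,HK}. It appears to be new even when $F$ is the area and $\psi$ is not constant. The bound $2-\beta$ in Theorem \ref{t:partial} is weaker than the bound $1$ known for the isotropic flow, and we do not know the optimal one. The isotropic description of the blowups by convex flows cannot follow from noncollapsing alone, as Remark \ref{r:hyper} shows.

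\medskip

{\bf Strategy of the proof.} Our argument resembles the min-max theory of De Philippis--De Rosa \cite{DD}, which suggests stability as a substitute for the monotonicity formula. They work with surfaces whose anisotropic mean curvature has a strict sign, so that at most two sheets can come together. They control blowups through the stability inequality, which is critical in dimension two. Then they treat multiplicity one and multiplicity two by separate arguments. For a mean convex flow the sign is given, but there is no smooth surface to which a stability inequality could be applied. We replace it by an inequality for the distance function from $K_t$, which holds across singularities. A logarithmic cutoff then shows that, around a point which survives for a long time, the flow is close to a static slab. Two cases remain:
\begin{itemize}
\item Near a boundary plane of multiplicity one, we prove smoothness by an improvement of flatness in the style of Savin \cite{Sa} and Wang \cite{Wa}. It is applied to two Lipschitz envelopes of the flow.
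\item Near a plane of multiplicity two, we show that the two sides are not joined by necks, so that each side is smooth. The Harnack inequality then shows that such a thin region is even thinner, in relative terms, at twice the scale. This is incompatible with the initial condition.
\end{itemize}
The outward minimality, the exclusion of necks and the use of the Harnack inequality for the distance between two sheets all have isotropic models in \cite{W1}.

\section{Preliminaries}

\subsection{Notation}
We write $x=(x',x_3)$. Balls in $\R^3$ and $\R^2$ are denoted by $B_r$ and $B'_r$, and $|E|$ is the Lebesgue measure of $E$. A \emph{slab} is a nonempty set $\{a\le x\cdot e\le b\}$ with $|e|=1$ and $-\infty\le a\le b\le+\infty$. Thus planes, half-spaces and $\R^3$ are slabs. The positive constants $c,C$ may change from line to line.

\subsection{Integrands}
The functions $F,\psi:\R^3\to[0,\infty)$ are positively one-homogeneous, and they are smooth and positive away from the origin. We assume that $F$ is even and that $D^2F(\nu)>0$ on $\nu^\perp$. The anisotropic perimeter of a set $E$ is $\mathbf F(E)=\int_{\partial^*E}F(\nu)$, and $H_F=\Div DF(\nu)$. We denote the dual norm by $F^\circ$ and set $G=F^2/2$, so that $c\le D^2G\le C$ away from the origin. Ellipticity gives
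\begin{equation}\label{ell}
c\Big(|q|-q\cdot\frac p{|p|}\Big)\le F(q)-DF(p)\cdot q\le C\frac{|q-p|^2}{|p|}\qquad\text{for all $q$ and all $p\ne0$.}
\end{equation}
For a function $g(x',t)$ we set
$$\cH g=\sum_{i,j\le2}F_{ij}(-\nabla g,1)\,\partial_{ij}g=\Div b(\nabla g),\qquad b(p)=D'F(0,1)-D'F(-p,1).$$
For a set lying below, respectively above, the graph of $g$, the flow \eqref{flow} reads
\begin{equation}\label{graph}
\partial_tg=\psi(-\nabla g,1)\,\cH g,\qquad\text{respectively}\qquad \partial_tg=\psi(\nabla g,-1)\,\cH g.
\end{equation}
The same operator $\cH$ appears in both equations because $F$ is even.

\subsection{The level set flow}
By \cite{CGG}, see also \cite{Gi}, equation \eqref{flow} defines a unique evolution $K_t$ of $K_0=\overline\Omega$ by compact sets. It commutes with translations, preserves inclusions, has the semigroup property and becomes empty in finite time. It agrees with the classical solution while the latter exists.

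Since $H_F>0$ on $\partial\Omega$, there is $\ell>0$ such that $K_\tau+B_{\tau/\ell}\subset K_0$ for small $\tau$. Hence $K_{t+\tau}+B_{\tau/\ell}\subset K_t$ for all $t$. It follows that $K_t=\{u\ge t\}$ for $t>0$, where $u$ is $\ell$-Lipschitz and vanishes outside $\Omega$.

A point is \emph{regular} if $u$ is smooth near it with $Du\neq0$. Equivalently, the level sets form a classical solution of \eqref{flow} there, and then $\psi(\nu)H_F=1/|Du|$. The other points of $\overline\Omega$ form the compact \emph{singular set} $\cS$. The singular set in spacetime is the graph of $u$ over $\cS$, and $u(\cS)$ is the set of singular times. We fix $t_0>0$ such that $u>2t_0$ on $\cS$.

Comparison with shrinking balls of the norm $F^\circ$ gives
\begin{equation}\label{nondeg}
u(x)\ge\min_{\overline{B_r(x)}}u+cr^2\qquad\text{whenever }B_r(x)\subset\Omega.
\end{equation}
In particular $u$ has no local minima in $\Omega$.

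We use the viscosity inequalities in the following form. Let $t>0$, and let $\varphi(y,s)$ be $C^2$ in $y$ and $C^1$ in $s$, with $\varphi(x,t)=0$ and $\nabla\varphi(x,t)\ne0$. The sign conditions on $\varphi$ are required only for $(y,s)$ near $(x,t)$ with $s\le t$.
\begin{itemize}
\item[(V1)] If $u(x)\ge t$, and $\varphi(y,s)\le0$ whenever $u(y)\ge s$, then at $(x,t)$ we have $\partial_s\varphi\ge\psi(\nabla\varphi)\Div DF(\nabla\varphi)$.
\item[(V2)] If $u(x)\le t$, and $\varphi(y,s)\ge0$ whenever $u(y)\le s$, then at $(x,t)$ we have $\partial_s\varphi\le\psi(\nabla\varphi)\Div DF(\nabla\varphi)$.
\end{itemize}

\subsection{Outward minimality}
We use the theorem of Schoen--Simon--Almgren \cite{SSA}: a set which locally minimizes $\mathbf F$ in an open subset of $\R^3$ has smooth boundary there.

\begin{Definition}
Let $O\subset\Omega$ be open and let $U$ be a union of components of $\{u<t\}\cap O$. A \emph{cutoff below the level $t$} is a function $\chi=\ind_U\,\gamma(t-u)$, where $\gamma:\R\to[0,1]$ is Lipschitz, nondecreasing, and zero on $(-\infty,\sigma]$ for some $\sigma>0$. If $U$ is not specified, then $U=\{u<t\}\cap\Omega$.
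\end{Definition}

\begin{Lemma}\label{l:out}
The following properties hold.
\begin{itemize}
\item[(i)] Let $\chi$ be a nonincreasing Lipschitz function of $u$. If $v\le\chi$ is Lipschitz and equals $\chi$ outside a compact subset of $\Omega$, then $\int_\Omega F(\nabla\chi)\le\int_\Omega F(\nabla v)$.
\item[(ii)] If $\chi$ is a cutoff and $\eta\ge0$ is Lipschitz with compact support in $O$, then
\begin{equation}\label{out}
\int\eta\,F(\nabla\chi)\le\int\chi\,F(-\nabla\eta).
\end{equation}
In particular $\int_{B_r(x)}|\nabla\chi|\le Cr^2$ if $B_{2r}(x)\subset O$.
\item[(iii)] If $U$ is as above, $x\in U$ and $B_r(x)\subset O$, then $|U\cap B_r(x)|\ge cr^3$.
\end{itemize}
\end{Lemma}

\begin{proof}
We follow the idea of \cite{W1}. Fix $t>0$ and let $E$ minimize $\mathbf F$ among the sets between $K_t$ and $K_0$. We identify $E$ with its support and set $s=\min_Eu$. Near $\partial\Omega$ the field $DF(-Du)$ is smooth and has positive divergence. So intersecting with $K_\tau$, for small $\tau$, strictly decreases $\mathbf F$ unless $E\subset K_\tau$. Hence $s>0$.

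Suppose that $s<t$, and let $x\in E$ satisfy $u(x)=s$. By \eqref{nondeg}, $u>s$ in the interior of $E$. Thus $x\in\partial E$. Near $x$ the set $E$ is locally minimizing, so $\partial E$ is smooth with $H_F=0$. Let $\rho$ be the signed distance from $\partial E$, positive outside $E$. If $u(y)\le s'\le s$, then $\rho(y)\ge(s-s')/\ell$. So $\varphi(y,s')=\rho(y)+(s'-s)/\ell$ contradicts (V2).

Therefore $K_t$ itself is a minimizer, and (i) follows from the coarea formula. For (ii) with $U=\{u<t\}\cap\Omega$, we may assume $\eta\le1$. We apply (i) to $v=(1-\eta)\chi$ and use $F(\nabla v)\le(1-\eta)F(\nabla\chi)+\chi F(-\nabla\eta)$. For general $U$, we apply this case to the test function $\eta\ind_U\min\{(t-u)/\sigma,1\}$.

Finally, letting $\chi\uparrow\ind_U$ in \eqref{out} with radial $\eta$, we see that for almost every $r$ the perimeter of $U$ in $B_r(x)$ is at most $Cm'(r)$, where $m(r)=|U\cap B_r(x)|>0$. The isoperimetric inequality gives $m^{2/3}\le Cm'$, and (iii) follows.
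\end{proof}

\subsection{Parabolic equations}
Besides the Schauder estimates and the strong maximum principle, we use the theory of Krylov--Safonov \cite{KS}, see \cite{IS}. Nonnegative solutions of linear uniformly parabolic equations with bounded measurable coefficients in nondivergence form satisfy the Harnack inequality and interior H\"older estimates. We also need the weak Harnack inequality. Let $v\ge0$ be a lower semicontinuous viscosity solution of $\partial_tv\ge\mathcal M^-(D^2v)$ in $B'_1\times(-1,0)$, where $\mathcal M^-$ is a Pucci operator. If $v\ge1$ on a third of $B'_{1/2}\times(-\frac12,-\frac14)$, then $v\ge c$ in $B'_{1/4}\times(-\frac1{16},0)$.

\section{The arrival time}
Given $\Lambda>0$, we define
$$r(x)=\max\Big\{r\ge0:\ \max_{\overline{B_r(x)}}u\ge u(x)+\Lambda r^2\Big\}\le\ell/\Lambda.$$
The core of the paper is the following statement.

\begin{Theorem}\label{t:main}
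There are positive constants $\Lambda,c,C_j$ with the following property. If $u(x)\ge t_0$ and $r=r(x)>0$, then $u$ is smooth in $B_{cr}(x)$, and in this ball
$$|Du|\ge cr,\qquad |D^ju|\le C_jr^{2-j}\quad\text{for every }j\ge1.$$
\end{Theorem}

We first show how it implies the results of the introduction.

\begin{proof}[Proof of Theorem \ref{t:noncoll}]
A regular point clearly has $r(x)>0$. So Theorem \ref{t:main} gives $\cS=\{x:u(x)\ge t_0,\ r(x)=0\}$. It also gives (a) and $|Du|\le C\dist(\cdot,\cS)$ outside $\cS$, since these bounds are trivial on $\overline\Omega\cap\{u\le t_0\}$. Hence the field equal to $Du$ outside $\cS$ and to $0$ on $\cS$ is Lipschitz.

If $x\in\cS$, then $u(y)\le u(x)+\Lambda|y-x|^2$ for all $y$. So $Du(x)=0$ whenever $u$ is differentiable at $x$. The above field therefore equals $Du$ almost everywhere, and $u\in C^{1,1}(\overline\Omega)$ with $\cS=\{Du=0\}$.

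Extend $u$ to a $C^{1,1}$ function on $\R^3$ which is negative outside $\overline\Omega$. Then $|u(y)-u(x)-Du(x)\cdot(y-x)|\le C|y-x|^2$. This gives the two tangent balls with radius $|Du(x)|/2C$, which is comparable to $1/H_F(x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:partial}]
Let $\delta$ be small and $|Du(x)|<\delta$. By \eqref{nondeg} and the bound on $D^2u$,
\begin{equation}\label{porous}
B_\delta(x)\text{ contains a ball of radius }c\delta\text{ on which }c\delta\le|Du|\le C\delta.
\end{equation}
In particular $\cS$ has no Lebesgue density points, so $|\cS|=0$.

We apply Lemma \ref{l:out}(i) with $\chi=-u$ and $v=-u-s\eta$, where $\eta\ge0$, and differentiate at $s=0$. This shows that $\Div DF(-Du)$ is a nonnegative measure. As the field is bounded, this measure gives mass at most $C\delta^2$ to $B_\delta(x)$. Outside $\cS$ it has density $1/\psi(-Du)$. Thus $\int_{B_\delta(x)}|Du|^{-1}\le C\delta^2$.

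Set $m(\delta)=\int_{\{|Du|<\delta\}}|Du|^{-1}$, and let $N(\delta)$ be the cardinality of a maximal $\delta$-separated subset of $\{|Du|<\delta\}$. The last estimate and \eqref{porous} give, for some constants $c_1<1<C_1$,
$$m(c_1\delta)\le m(\delta)\le C\delta^2N(\delta)\le C'\big(m(C_1\delta)-m(c_1\delta)\big).$$
Hence $m(c_1\delta)\le\frac{C'}{1+C'}m(C_1\delta)$. By iteration $m(\delta)\le C\delta^\beta$ for some $\beta>0$, and then $N(\delta)\le C\delta^{\beta-2}$. So $\cS$ is covered by $C\delta^{\beta-2}$ balls of radius $\delta$, on each of which $u$ oscillates by at most $C\delta^2$. Both (a) and (b) follow.
\end{proof}

\begin{Remark}\label{r:hyper}
Let $F(p)=|p|$ and $0<a<1$, and let $\psi(\nu)=(1-a+(1+a)\nu_3^2)^{-1}$ on the unit sphere. Then $u=\frac12(ax_3^2-|x'|^2)$ solves $\psi(-Du)\Div DF(-Du)=1$ away from the origin. It is the arrival time of an ancient noncollapsed flow whose surfaces are hyperboloids. Ancient noncollapsed solutions of the isotropic flow, by contrast, are convex \cite{HK}.
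\end{Remark}

\section{Proof of Theorem \ref{t:main}}
A \emph{blowup sequence} is a sequence
$$u_k(y)=r_k^{-2}\big(u(x_k+r_ky)-t_k\big),\qquad r_k\to0,$$
with $t_k$ and $u(x_k)$ bounded away from zero. We write $K^k_t=\{u_k\ge t\}$. The properties (V1), (V2), \eqref{nondeg} and Lemma \ref{l:out} are scale invariant, so they hold for $u_k$ on any bounded region of spacetime when $k$ is large. We define
$$\ou(y)=\sup_{y_k\to y}\limsup_k u_k(y_k),\qquad\uu(y)=\inf_{y_k\to y}\liminf_ku_k(y_k).$$
By the compactness of $\Gamma$-convergence, we always pass to a subsequence for which each of these values is the limit of $u_k(y_k)$ for some $y_k\to y$.

Three auxiliary results are proved in Section \ref{s:tech}, and an $\eps$-regularity theorem is proved in Section \ref{s:app}. None of them depends on the present section.

\subsection{Flatness}
\begin{Proposition}\label{p:flat}
Let $u_k$ be a blowup sequence with $u_k(0)\to+\infty$. Up to a subsequence, there is a slab $S$ such that
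$$\ou=+\infty\ \text{ on }S,\qquad\uu=+\infty\ \text{ in the interior of }S,\qquad\ou=-\infty\ \text{ outside }S.$$
In particular, for every $t$, $K^k_t\to S$ locally in the Hausdorff distance.
\end{Proposition}

\begin{proof}
\emph{Step 1: Choice of a time.} Let $T_k=u_k(0)$. We apply Proposition \ref{p:dist} on the interval $(T_k/2,T_k)$ and in the ball centered at $0$ of radius $T_k^{1/5}$. We obtain times $\tau_k\to\infty$ and measures $f_k$ of total mass at most $CT_k^{-1/5}$. If $d_k$ is the $F^\circ$-distance from $K^k_{\tau_k}$ and $z_k=DF(\nabla d_k)$, then $\mu_k=f_k-\Div z_k\ge0$ in $\{d_k>0\}$, within that ball. Up to a subsequence, $d_k$ converges locally uniformly to the distance $d$ from a closed set $K^*\ni0$. Note that $\ou=+\infty$ on $K^*$.

We use \eqref{volume} with a standard test function $\phi$, bound $\int\phi F(\nabla\chi)$ by Lemma \ref{l:out}(ii), and let $\chi\uparrow\ind_{\{d_k>0\}}$. For fixed $r$ and $s$ we get
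\begin{equation}\label{tube}
|\{0<d_k<s\}\cap B_r|\le Csr^2+o(1).
\end{equation}
Next let $\phi$ be equal to $1$ on $B_R$, to $2-\log|x|/\log R$ on $B_{R^2}\setminus B_R$, and to $0$ elsewhere. Summing \eqref{tube} over dyadic annuli, we see that the right-hand side of \eqref{stab} is at most $Cs^2/\log R+o(1)$.

Let $Q\subset\{d>0\}$ be compact and fix $s>2\max_Qd$. For large $R$ and $k$, the function $\eta$ in \eqref{stab} is at least $1/2$ on $Q$. We let first $k\to\infty$ and then $R\to\infty$. Taking $\chi\uparrow\ind_{\{d_k>0\}}$, or $\chi=\chi_k:=\min\{(T-u_k)_+,1\}$ with $T\in\R$ fixed, we obtain respectively
\begin{equation}\label{vanish}
\mu_k(Q)\to0,\qquad\int_Q\big(F(\nabla\chi_k)-z_k\cdot\nabla\chi_k\big)\to0.
\end{equation}

\emph{Step 2: $K^*$ is a slab.} The $d_k$ are uniformly semiconcave on compact subsets of $\{d>0\}$, so their gradients converge almost everywhere there. By \eqref{vanish}, the field $z=DF(\nabla d)=DG(\nabla d)$ is divergence free in $\{d>0\}$. This equation is uniformly elliptic, so $d\in C^{1,\alpha}_{\rm loc}$ by the theorem of De Giorgi. Since $F(\nabla d)=1$, Schauder theory shows that $d$ is smooth in $\{d>0\}$.

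Differentiating $F(\nabla d)=1$ gives $Dz\,z=0$. Therefore
$$0=\Div(Dz\,z)=\tr\big((Dz)^2\big)=\tr\big((D^2G(\nabla d)\,D^2d)^2\big),$$
which forces $D^2d=0$. So on each component of $\{d>0\}$ the function $d$ is affine, and it vanishes on the boundary. Each component is thus a half-space, and after a rotation $K^*=\{a\le x_3\le b\}$.

\emph{Step 3: Convergence in measure.} By Lemma \ref{l:out}(ii), for each $T$ the functions $\chi_k$ are bounded in $BV_{\rm loc}$. Up to a subsequence, $u_k$ therefore converges almost everywhere to some $v:\R^3\to[-\infty,+\infty]$. Since $s$ is arbitrary in \eqref{tube}, $v=+\infty$ almost everywhere in $K^*$.

On compact subsets $Q$ of $\{x_3>b\}$, semiconcavity implies that $\nabla d_k/|\nabla d_k|\to e_3$ in $L^\infty$. Hence \eqref{vanish} and \eqref{ell} give
\begin{equation}\label{vertical}
\int_Q\big(|\nabla\chi_k|-\partial_3\chi_k\big)\to0.
\end{equation}
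Thus in $\{x_3>b\}$ the limit $v$ is a nonincreasing function of $x_3$ alone. Symmetrically, it is a nondecreasing function of $x_3$ in $\{x_3<a\}$.

Each set $\{v>t\}$ is then a slab up to a null set. In the interior of this slab $\uu\ge t$ by Lemma \ref{l:out}(iii), and so $\uu=+\infty$ by Lemma \ref{l:slab}. We conclude that there is a slab $S\supset K^*$ such that $\ou=+\infty$ on $S$, $\uu=+\infty$ in its interior, and $v=-\infty$ almost everywhere outside $S$.

Outside $S$ we have $\chi_k\to1$ almost everywhere. So $\int\phi\,\partial_3\chi_k\to0$ for every test function $\phi$ supported there, and \eqref{vertical} and its counterpart in $\{x_3<a\}$ give
\begin{equation}\label{noarea}
\nabla\chi_k\to0\quad\text{in }L^1_{\rm loc}(\R^3\setminus S).
\end{equation}

\emph{Step 4: Nothing survives outside $S$.} Suppose that $y_k\to y\notin S$ and $u_k(y_k)\ge T+2$ for some $T\in\R$. Let $B_{2\rho}(y)$ be disjoint from $S$. We apply Proposition \ref{p:dist} again, now on the interval $(T+1,T+2)$ and in $B_{2\rho}(y)$. We obtain a new distance function $\tilde d_k$, vanishing at $y_k$, and a measure of mass at most $C\rho^4$.

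We use \eqref{volume} with $\chi=\chi_k$, $s=\delta\rho$ and $\phi=(1-|x-y|^2/\rho^2)_+^4$. By Young's inequality, $C|\nabla\phi|\le\phi/2s+C's^3\rho^{-4}$. Together with \eqref{noarea}, this yields
$$cs^2\le\liminf_k\frac1{2s}\int_{\{\tilde d_k<s\}}\chi_k\phi\le Cs^3\rho^{-1}+C\rho^4.$$
That is, $c\delta^2\le C\delta^3+C\rho^2$. This is false if first $\delta$ and then $\rho$ are chosen small.
\end{proof}

\subsection{Separation of the sheets}
When $S$ is a plane, Proposition \ref{p:flat} does not rule out small necks joining its two sides. The next lemma does.

\begin{Lemma}\label{l:neck}
Assume that $S=\{x_3=0\}$ in Proposition \ref{p:flat}, and fix $R$ and $T$. For large $k$, no path in $\{u_k<T\}\cap B_R$ joins $\{x_3\ge1\}$ to $\{x_3\le-1\}$.
\end{Lemma}

\begin{proof}
Let $\delta_t$ be the Euclidean distance from $K_t$, with $\delta_t=+\infty$ if $K_t$ is empty. Arguing by contradiction with Proposition \ref{p:flat}, we find $\Lambda_1$ such that the following holds for all small $\rho$, all $y$, and all $t$ above a given positive bound. Setting $t'=t+\Lambda_1\rho^2$, either
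\begin{itemize}
\item[(i)] $\delta_{t'}(y)\ge10\rho$, or
\item[(ii)] there is a slab $S_y$ with $|\delta_t-\dist(\cdot,S_y)|\le\rho/10$ in $B_{10\rho}(y)$.
\end{itemize}

We claim that a path on which $\delta_t\ge\rho$ can be replaced by a path on which $\delta_{t'}\ge2\rho$. The new path lies within distance $4\rho$ of the old one, and the endpoints move by at most $3\rho$.

To see this, choose consecutive points $y_i$ on the path with $|y_i-y_{i+1}|\le\rho/2$. In case (i) let $y_i^*=y_i$. Otherwise let $y_i^*$ be obtained by moving $y_i$ away from $S_{y_i}$, orthogonally, by $3\rho$. In the latter case $\delta_t\ge\rho/2$ on $[y_i,y_i^*]$ and $\delta_t(y_i^*)\ge3\rho$.

If (i) holds at $y_i$ or at $y_{i+1}$, then $\delta_{t'}\ge6\rho$ on $[y_i^*,y_{i+1}^*]$. If not, then $\delta_t\ge\rho/2$ on the broken line $y_i^*y_iy_{i+1}y_{i+1}^*$, so this line lies in one half-space of $\R^3\setminus S_{y_i}$. The distance from $S_{y_i}$ is affine in that half-space. Hence $\delta_{t'}\ge\delta_t\ge2\rho$ on $[y_i^*,y_{i+1}^*]$, and the claim is proved.

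Suppose now that a path as in the statement exists for a large $k$. It has distance at least $\rho$ from $K^k_T$, for some $\rho\in(0,1/32)$. We apply the claim to $u_k$ repeatedly, until this lower bound first reaches $1/32$. The total displacement is at most $1/4$, and the total time elapsed is at most $\Lambda_1$. The final path crosses $S\cap B_{R+1}$ and has distance at least $1/32$ from $K^k_{T+\Lambda_1}$. This contradicts $K^k_{T+\Lambda_1}\to S$.
\end{proof}

\begin{Proposition}\label{p:sheets}
For every $t_*>0$ there are $\Lambda>1$ and $\rho_0>0$ with the following property. Let $\rho\le\rho_0$, $t\ge t_*$ and $u(y)\ge t+\Lambda\rho^2$. Then, in suitable orthonormal coordinates centered at $y$,
$$K_s\cap B_{4\rho}=\{g^-(x',s)\le x_3\le g^+(x',s)\}\cap B_{4\rho}\qquad\text{for }|s-t|<\rho^2.$$
Here $g^-<g^+$. Each of $g^\pm$ is either identically $\pm\infty$, or a smooth solution of the corresponding equation in \eqref{graph} on $B'_{4\rho}\times(t-\rho^2,t+\rho^2)$ with
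$$|g^\pm|\le6\rho,\qquad|\nabla g^\pm|\le1/10,\qquad\operatorname{osc}g^\pm\le\rho/10.$$
\end{Proposition}

\begin{proof}
If not, we obtain a blowup sequence with $u_k(0)\to+\infty$ for which the conclusion fails with $y=0$, $t=0$ and $\rho=1$. Let $S$ be given by Proposition \ref{p:flat}. It suffices to show that, on bounded regions of spacetime and for large $k$, the boundary of $K^k_s$ consists of exactly one graph for each component of $\R^3\setminus S$, converging smoothly to the boundary of that component.

Fix such a component and move it to $\{x_3>0\}$. For large $R$ and $T$, let $U_k$ be the component of $\{u_k<T\}\cap B_R$ containing $e_3$. By Proposition \ref{p:flat}, there are $\eps_k\to0$ such that $u_k<-T$ on $B_R\cap\{x_3>\eps_k\}$. We may also assume that $U_k\subset\{x_3>-\eps_k\}$. This follows from Proposition \ref{p:flat} if $S$ has interior points, and from Lemma \ref{l:neck} if it is a plane. Theorem \ref{t:eps} then gives the graph.

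Any component of $\{u_k<T\}\cap B_R$ which does not arise in this way lies in a vanishing neighborhood of $\partial S$. By Lemma \ref{l:out}(iii), it does not meet $B_{R-1}$ for large $k$. Finally, two graphs cannot touch at a time $s<T$, since they belong to different components of $\{u_k<T\}\cap B_R$.
\end{proof}

By interior estimates, all derivatives of the finite functions $g^\pm$ obey scale invariant bounds on compact subsets. Let $u_k$ be a blowup sequence with $\ou(y)>t+\Lambda\rho^2$. We can apply Proposition \ref{p:sheets} at points $y_k\to y$ with $u_k(y_k)\to\ou(y)$. Along a subsequence the graphs converge smoothly to solutions $g^-\le g^+$, which we call the \emph{limit sheets at $(y,t,\rho)$}.

The speeds $-\partial_tg^+$ and $\partial_tg^-$ are nonnegative and solve linear parabolic equations. Suppose that both sheets are finite, before or after passing to the limit. Then \eqref{graph} gives $\cH g^+\le0\le\cH g^-$, so $w=g^+-g^-$ satisfies
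\begin{equation}\label{gap}
\partial_tw=\omega\,(\cH g^+-\cH g^-)=\omega\Div(A\nabla w)\le0.
\end{equation}
Here $A=\int_0^1Db(\nabla g^-+\theta\nabla w)\,d\theta$ is smooth and uniformly elliptic. The measurable function $\omega$ is a convex combination of the two mobilities in \eqref{graph}, so $c\le\omega\le C$.

\subsection{Multiplicity one}
We call $y$ a \emph{jump point} of a blowup sequence if $\uu(y)<\ou(y)$.

\begin{Lemma}\label{l:jump}
Every jump point lies on a plane $\Pi$ on which $\uu=-\infty$ and $\ou$ is a constant $T>-\infty$. If $y\in\Pi$ and $t+\Lambda\rho^2<T$, then one of the limit sheets at $(y,t,\rho)$ is static and coincides with $\Pi$ in $B_\rho(y)$.
\end{Lemma}

\begin{proof}
Let $y$ be a jump point, and let $\uu(y)<t<\ou(y)-\Lambda\rho^2$. At time $t$, the point $y$ is a limit of points outside $K^k_t$. At every time $s$ with $|s-t|<\rho^2$, it is a limit of points of $K^k_s$. So one of the limit sheets passes through $y$ at time $t$, and by monotonicity at all later times. Its speed vanishes there. By the strong maximum principle the sheet is static.

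Let $\Gamma$ be the part of this sheet over $B'_{2\rho}$. On $\Gamma$ we have $\uu\le t-\rho^2$ and $\ou\ge t+\rho^2$. If $\uu(y)$ were finite, we could fix a small $\rho$ and let $t\downarrow\uu(y)$, which gives a contradiction. Thus $\uu=-\infty$ at every jump point. Consequently the construction of $\Gamma$ applies for all $\rho>0$ and all $t<\ou(y)-\Lambda\rho^2$.

Choose $s_k\to-\infty$ so slowly that $u_k-s_k$ is a blowup sequence and every point of $\{\uu=-\infty\}$ is a limit of points where $u_k<s_k$. Let $S$ be the slab given by Proposition \ref{p:flat} for $u_k-s_k$, after recentering at points $y_k\to y$ with $u_k(y_k)\to\ou(y)$. A jump point of $u_k$ belongs to $S$ but not to its interior.

Hence $\Gamma$ lies in the plane $\Pi\subset\partial S$ through $y$, and it contains $\Pi\cap\overline{B_\rho(y)}$. As $\rho$ is arbitrary, all points of $\Pi$ are jump points, and
$$\ou(y')\ge\ou(y)-\Lambda|y-y'|^2\qquad\text{for all }y,y'\in\Pi.$$
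Subdividing a segment into many short pieces shows that $\ou$ is constant on $\Pi$.
\end{proof}

\begin{Proposition}\label{p:vol}
For every $t_*>0$ there is $\kappa>0$ such that
$$\Theta(y,r):=r^{-3}\,|K_{u(y)-r^2}\cap B_r(y)|\ge\kappa\qquad\text{whenever }u(y)\ge t_*\text{ and }0<r^2\le t_*/2.$$
\end{Proposition}

\begin{proof}
Suppose not, and take $y_k,\bar r_k$ with $\Theta(y_k,\bar r_k)\to0$. Choose $r_k\in[\bar r_k,\sqrt{t_*/2}]$ at which $\Theta(y_k,\cdot)$ is within a factor $3/2$ of its infimum on this interval. Since $u$ is Lipschitz, $\Theta(y,r)\ge cr^3$, and so $r_k\to0$. For large $k$ we thus have
\begin{equation}\label{select}
\Theta(y_k,r_k)\to0,\qquad\Theta(y_k,2r_k)\ge\tfrac23\,\Theta(y_k,r_k).
\end{equation}
Consider the blowup sequence centered at $y_k$ at scale $r_k$, with $u_k(0)=0$. Since $|K^k_{-1}\cap B_1|\to0$, the origin is a jump point. Let $\Pi=\{x_3=0\}$ be the plane of Lemma \ref{l:jump}, so that $\ou\ge0$ on $\Pi$.

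\emph{Step 1: The limit is a double plane.} Call a time $t<0$ \emph{thin} if $|K^k_t\cap B_\sigma|\to0$ for some $\sigma>0$. All times in $[-1,0)$ are thin. Let $t$ be thin and set $\rho^2=|t|/2\Lambda$. Then both limit sheets at $(0,t,\rho)$ are finite, and they agree near the origin at time $t$. By \eqref{gap} and the strong maximum principle, they agree on $B'_{4\rho}\times(t-\rho^2,t]$. So all times in $(t-\rho^2,t]$ are thin, and by Lemma \ref{l:jump} the limit of $K^k_t$ in $B_\rho$ lies in $\Pi$. It follows that every negative time is thin and that $\ou=-\infty$ outside $\Pi$.

We now apply Proposition \ref{p:sheets} at all points of $\Pi$. On each compact subset of $\R^3\times(-\infty,0)$ and for large $k$, we get
$$K^k_t=\{g_k^-\le x_3\le g_k^+\},\qquad g_k^\pm\to0\ \text{ smoothly}.$$

\emph{Step 2: The thickness is asymptotically constant.} Let $h_k=(g_k^+-g_k^-)(0,-\frac12)>0$ and $w_k=(g_k^+-g_k^-)/h_k$. These functions solve \eqref{gap}, with matrices converging smoothly to the constant matrix $A_0=Db(0)$. The Harnack inequality bounds them locally for $t<-1/2$, and monotonicity in time bounds them locally for all $t<0$. By the H\"older estimates, a subsequence converges locally uniformly to a continuous function $w\ge0$ with $w(0,-\frac12)=1$. In the sense of distributions,
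$$C\Div(A_0\nabla w)\le\partial_tw\le0.$$
Each $w(\cdot,t)$ is therefore a nonnegative supersolution of a constant coefficient elliptic equation on $\R^2$, and hence constant. The inequalities then give $\partial_tw=0$, so $w\equiv1$.

Consequently $|K^k_{-R^2}\cap B_R|=(1+o(1))\pi R^2h_k$ for $R=1,2$. This means that $\Theta(y_k,2r_k)/\Theta(y_k,r_k)\to1/2$, which contradicts \eqref{select}.
\end{proof}

\subsection{Regularity}
\begin{proof}[Proof of Theorem \ref{t:main}]
By Proposition \ref{p:vol}, the slab in Proposition \ref{p:flat} satisfies $|S\cap B_R|\ge\kappa R^3$ for all $R$. So it is a half-space or $\R^3$. The proof of Proposition \ref{p:sheets} now shows that, for suitable $\Lambda$ and $\rho_0$, at most one of $g^\pm$ is finite. We fix such constants for $t_*=t_0/2$, with $\Lambda\ge\ell/\rho_0$.

\emph{Step 1: If a blowup sequence with $t_k\ge t_0$ has a jump point, then $\uu=+\infty$ somewhere.} Let $\Pi$ and $T$ be as in Lemma \ref{l:jump}, and fix $t<T-\Lambda$. For each $y\in\Pi$, the only limit sheet at $(y,t,1)$ coincides with $\Pi$ in $B_1(y)$. So $\uu>t$ on one half of $B_1(y)\setminus\Pi$, and $\ou<t$ on the other half. The first half lies on the same side of $\Pi$ for all $y$, by connectedness. Hence $\uu>t$ on an open slab, and Lemma \ref{l:slab} applies.

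\emph{Step 2: Bounds on the speed.} Let $t=u(x)\ge t_0$ and $r=r(x)>0$. Then $r\le\rho_0$, and there is $y\in\overline{B_r(x)}$ with $u(y)\ge t+\Lambda r^2$. By Proposition \ref{p:sheets}, the flow in $B_{4r}(y)$ is a single graph $g$, which passes through $x$ at time $t$. We claim that
\begin{equation}\label{speed}
c/r\le|\partial_sg|\le C/r\qquad\text{on }B'_{2r}\times[t-r^2/2,\,t+r^2/2].
\end{equation}
The upper bound is an interior estimate. Suppose that the lower bound fails along a sequence $x_k$. Since $|\partial_sg|\ge1/\ell$, we have $r(x_k)\to0$. Consider the blowup sequence centered at $x_k$ at scale $r(x_k)$, with $u_k(0)=0$. The limit graph has zero speed at an interior point. By the strong maximum principle it is static at all earlier times, so there is a jump point. But the definition of $r(x_k)$ gives $u_k(y)\le\Lambda\max\{1,|y|^2\}$ for all $y$. This contradicts Step 1.

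\emph{Step 3: Conclusion.} By \eqref{speed}, the graphs sweep out a ball $B_{cr}(x)$. In this ball $u$ is determined by the relation $x_3=g(x',u)$. The implicit function theorem, \eqref{speed} and the scale invariant bounds on $g$ give $|Du|\ge cr$ and $|D^ju|\le C_jr^{2-j}$.
\end{proof}

\section{Technical Propositions}\label{s:tech}
All statements in this section are scale invariant. For $0<t\le\max u$ we set
$$d_t(x)=\min_{y\in K_t}F^\circ(x-y),\qquad z_t=DF(\nabla d_t).$$
Outside $K_t$ the function $d_t$ is locally semiconcave, and $z_t\cdot\nabla d_t=F(\nabla d_t)=1$ almost everywhere. It is classical that the distance from a moving front is a supersolution of a parabolic equation, see \cite{BSS}. We need the following distributional consequence.

\begin{Proposition}\label{p:dist}
Let $0<t_1<t_2\le\max u$ and let $B$ be a ball. There are a time $t\in(t_1,t_2)$ and a nonnegative measure $f$ on $B$ such that
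$$f(B)\le\frac C{t_2-t_1}\int_Bd_{t_2},\qquad\Div z_t\le f\quad\text{in }B\setminus K_t,$$
where $C$ depends only on $F$ and $\psi$.
\end{Proposition}

\begin{proof}
We first prove that, if $s_1<s_2$ and $\eta\ge0$ is smooth with compact support disjoint from $K_{s_1}$, then
\begin{equation}\label{integrated}
-\int_{s_1}^{s_2}\!\!\int z_t\cdot\nabla\eta\le C\int(d_{s_2}-d_{s_1})\,\eta.
\end{equation}
For $\tau>0$ define
$$D(x,t)=\min_{y\in\overline\Omega}\Big\{F^\circ(x-y)+\frac{(t-u(y))_+^2}\tau\Big\}.$$
This function is Lipschitz and nondecreasing in $t$, and it increases to $d_t(x)$ as $\tau\downarrow0$. Let $t\in[s_1,s_2]$, let $x$ be near the support of $\eta$, and let $\tau$ be small. Then every minimizer $y$ has $u(y)>0$ and stays at a definite distance from $x$. So $D$ is semiconcave in $x$ there, uniformly in $\tau$.

At almost every such $(x,t)$, the function $D$ is differentiable in $t$ and twice differentiable in $x$. If $y$ is a minimizer, then
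$$F(\nabla D)=1,\qquad\partial_tD=2(t-u(y))_+/\tau.$$
Moreover $D(\cdot,t)$ is affine on the segment $[x,y]$, which has direction $DF(\nabla D)$. Let $P$ be a paraboloid touching $D(\cdot,t)$ from below at $x$. The function
$$\varphi(\tilde y,s)=P(\tilde y+x-y)-F^\circ(x-y)-(t-s)_+^2/\tau$$
satisfies the assumptions of (V1) at $(y,u(y))$. Letting $D^2P$ tend to $D^2D$, we get
$$\tr\big(D^2G(\nabla D)\,D^2D\big)=\tr\big(D^2F(\nabla D)\,D^2D\big)\le C\,\partial_tD\qquad\text{almost everywhere}.$$

Let $D_\sigma$ be a mollification of $D$ in $x$. By semiconcavity, the functions $\Div DG(\nabla D_\sigma)$ are uniformly bounded above. They converge almost everywhere to the left-hand side. By Fatou's lemma, $\Div DG(\nabla D)\le C\partial_tD$ in the sense of distributions. We integrate in $t$ and let $\tau\to0$. The gradients converge almost everywhere by uniform semiconcavity, and \eqref{integrated} follows.

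The function $m(t)=\int_Bd_t$ is nondecreasing. So there is $t\in(t_1,t_2)$ at which $m'(t)$ exists and is at most $m(t_2)/(t_2-t_1)$. Let $f$ be a weak subsequential limit in $B$ of $C(d_t-d_{t-h})/h$ as $h\downarrow0$. Since $K_{t-h}\downarrow K_t$, we have $z_{t-h}\to z_t$ almost everywhere outside $K_t$. We conclude by dividing \eqref{integrated} on $[t-h,t]$ by $h$.
\end{proof}

The second estimate below takes the place of the stability inequality. It compares $K_t$ with its enlargements $\{d_t\le s\phi\}$.

\begin{Proposition}
Let $t$, $f$ and $B$ be as in Proposition \ref{p:dist}. Write $d=d_t$, $z=z_t$ and $\mu=f-\Div z$. Let $\chi$ be a cutoff below the level $t$, and let $0\le\phi\le1$ be Lipschitz with compact support in $B\cap\Omega$. Let $s>0$ and $\eta=(\phi-d/s)_+$. Then
\begin{equation}\label{volume}
\frac1s\int_{\{d<s\}}\chi\phi\le\int\phi\,F(\nabla\chi)+C\int_{\{d<s\}}\chi|\nabla\phi|+\int\phi\,df,
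\end{equation}
\begin{equation}\label{stab}
\int\eta\chi\,d\mu+\int\eta\big(F(\nabla\chi)-z\cdot\nabla\chi\big)\le Cs\int_{\{0<d<s\}}|\nabla\phi|^2+\int\phi\,df.
\end{equation}
Both terms on the left-hand side of \eqref{stab} have nonnegative integrands.
\end{Proposition}

\begin{proof}
The cutoff $\chi$ vanishes near $K_t$. We obtain \eqref{volume} by testing $\Div z\le f$ with $\chi\phi\,(1-d/s)_+$ and using $z\cdot\nabla d=1$ and $z\cdot\nabla\chi\le F(\nabla\chi)$.

By the definition of $\mu$, the left-hand side of \eqref{stab} equals
$$\int\eta\chi\,df+\int\eta\,F(\nabla\chi)+\int\chi\,z\cdot\nabla\eta.$$
By \eqref{out}, this is at most
$$\int\phi\,df+\int\chi\,\big(F(-\nabla\eta)-z\cdot(-\nabla\eta)\big).$$
Where $\eta>0$ and $\chi>0$, we have $0<d<s$, $-\nabla\eta=\nabla d/s-\nabla\phi$ and $z=DF(\nabla d/s)$. So by \eqref{ell} the last integrand is at most $Cs|\nabla\phi|^2$.
\end{proof}

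\begin{Lemma}\label{l:slab}
Let $u_k$ be a blowup sequence. If $\uu\ge t>-\infty$ in the interior of a slab, then $\uu=+\infty$ there.
\end{Lemma}

\begin{proof}
It suffices to show that $\uu=+\infty$ on $\{|x_3|<h\}$ whenever $\uu\ge t$ on $\{|x_3|\le h\}$. Fix $s_0>0$. For $0\le s\le s_0$ and $R>Ms_0+1$, set
$$\varphi=\frac{x_3^2}{h^2}+\zeta-1,\qquad\zeta=\exp\big(\sqrt{1+|x'|^2}+Ms-R\big).$$
On $\{\varphi=0\}$ we have $\nabla\varphi\ne0$. The matrix $\psi(\nabla\varphi)D^2F(\nabla\varphi)$ is bounded and annihilates $\nabla\varphi$. Therefore
$$\psi(\nabla\varphi)\Div DF(\nabla\varphi)\le C\zeta+\frac C{h^2}\frac{|\nabla\zeta|^2}{|\nabla\varphi|^2}\le C(1+h^{-2})\,\zeta\qquad\text{on }\{\varphi=0\}.$$
For the last inequality we use $|\nabla\varphi|\ge1/h$ where $\zeta\le1/2$, and $|\nabla\varphi|\ge|\nabla\zeta|$ elsewhere. We choose $M$, independent of $R$, so that the right-hand side is less than $\partial_s\varphi=M\zeta$.

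For large $k$ we have $u_k>t-1$ on the compact set $\{\varphi(\cdot,0)\le0\}$. Suppose that $\{\varphi(\cdot,s)\le0\}$ meets $\{u_k\le t-1+s\}$ at a first time $s\le s_0$. By \eqref{nondeg} they meet only where $\varphi=0$, and this contradicts (V2). So $\uu\ge t-1+s_0$ on $\{\varphi(\cdot,s_0)<0\}$. We let $R\to\infty$ and then $s_0\to\infty$.
\end{proof}

\section{Appendix: An $\eps$-regularity theorem}\label{s:app}

\begin{Theorem}\label{t:eps}
Let $u_k$ be a blowup sequence, let $R,T>4$, and let $U_k$ be a component of $\{u_k<T\}\cap B_R$. Assume that, for some $\eps_k\to0$,
$$B_R\cap\{x_3>\eps_k\}\subset U_k\cap\{u_k<-T\},\qquad U_k\subset\{x_3>-\eps_k\}.$$
Then for large $k$ and $|t|<T-2$,
$$U_k\cap\{u_k<t\}\cap B_{R-3}=\{x_3>g_k(x',t)\}\cap B_{R-3},$$
where $g_k$ solves the first equation in \eqref{graph} and $g_k\to0$ smoothly.
\end{Theorem}

Let $O\subset\Omega$ be a ball and let $U$ be a component of $\{u<T\}\cap O$. Let $x\in U$, with $B_r(x)\subset O$ and $u(x)>r^2$. We say that $U$ is \emph{$\eps$-flat at $(x,r)$ in the direction $e$} if
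\begin{align*}
B_r(x)\cap\{y:(y-x)\cdot e>\eps r\}&\subset U\cap\{u<u(x)-r^2\},\\
B_r(x)\cap U\cap\{u\le u(x)\}&\subset\{y:(y-x)\cdot e\ge-\eps r\}.
\end{align*}
This notion is invariant under rescaling. The theorem follows from an improvement of flatness.

\begin{Lemma}\label{l:improve}
There are $\eps_0,\theta\in(0,1)$ and $C$ with the following property. If $U$ is $\eps$-flat at $(x,r)$ in the direction $e$ and $\eps\le\eps_0$, then $U$ is $\eps/2$-flat at $(x,\theta r)$ in a direction $e'$ with $|e'-e|\le C\eps$.
\end{Lemma}

\begin{proof}
We normalize $x=0$, $r=1$, $u(x)=0$ and $e=e_3$. The rotated integrands and mobilities range in a compact family.

\emph{Step 1: Lipschitz envelopes.} For $t\in[-1,0]$ let
$$K'_t=B_1\setminus(U\cap\{u<t\}),\qquad L'_t=B_1\cap U\cap\{u\le t\}.$$
For $|x'|<1/2$ define
$$g^+(x',t)=\max_{y\in K'_t}\big(y_3-|y'-x'|\big),\qquad g^-(x',t)=\min_{y\in L'_t}\big(y_3+|y'-x'|\big).$$
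The extrema are attained with $|y'-x'|\le2\eps$, and $-\eps\le g^-\le g^+\le\eps$. Both functions are $1$-Lipschitz in $x'$ and nonincreasing in $t$. They are also left continuous in $t$; for $g^-$ this follows from \eqref{nondeg}. The function $g^+$ is upper semicontinuous and $g^-$ is lower semicontinuous.

Suppose that $\phi$ touches $g^+$ from above at $(x',t)$, and let $y$ be a maximizer. Then $y\in U$, and near $y$ the sets $K'_s$ agree with $K_s$. So (V1) applies at $(y,t)$ to
$$\varphi(\tilde y,s)=\tilde y_3-|y'-x'|-\phi(\tilde y'+x'-y',s).$$
Hence $g^+$ is a viscosity subsolution of $\partial_tg=\psi(-\nabla g,1)\cH g$. In the same way, (V2) shows that $g^-$ is a supersolution. Test functions have gradient of length at most $1$, so the equation is uniformly parabolic.

\emph{Step 2: The envelopes agree on most of $Q=B'_{1/4}\times(-\frac12,0)$.} We claim that
\begin{equation}\label{agree}
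|\{g^-<g^+\}\cap Q|\le C\eps^2.
\end{equation}
Let $g$ be a sup-convolution of $g^+$ in $(x',t)$. It is a semiconvex subsolution with $\partial_tg\le0$. So $\Div b(\nabla g)\ge C\partial_tg$ almost everywhere, and hence in the sense of distributions, by the mollification argument of Proposition \ref{p:dist}. We test with $(g+\eps)\xi(x')^2$, where $\xi$ is a standard cutoff function, and use $\int|\partial_tg|\,dt\le2\eps$. This gives $\int_Q|\nabla g^+|^2\le C\eps^2$. Similarly, inf-convolutions $g$ of $g^-$ satisfy $\Div b(\nabla g)\le0$, and testing with $(\eps-g)\xi^2$ gives $\int_Q|\nabla g^-|^2\le C\eps^2$.

Thus, outside a subset of $Q$ of measure $C\eps^2$, both spatial gradients exist and have length less than $1$. At such a point the extrema defining $g^\pm$ are attained with $y'=x'$. So both points $(x',g^\pm(x',t))$ belong to $U\cap\{u=t\}$. It remains to estimate the set of $(x',t)$ for which the vertical line over $x'$ meets $U\cap\{u=t\}$ more than once.

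Consider the cutoff $\chi=\ind_U\min\{(-u)_+,1\}$. It vanishes for $x_3<-\eps$ and equals $1$ for $x_3>\eps$. Let $0\le\xi\le1$ be supported in $B'_{1/2}$ and equal to $1$ on $B'_{1/4}$. Set $\eta=(3\xi(x')-1-x_3/\eps)_+$ for $x_3\ge-\eps$, and extend it with compact support. For the constant vector $z=DF(e_3)$ we have $\int z\cdot\nabla(\eta\chi)=0$. Hence \eqref{out} and \eqref{ell} give
$$\int\eta\big(F(\nabla\chi)-z\cdot\nabla\chi\big)\le\int\chi\big(F(-\nabla\eta)-z\cdot(-\nabla\eta)\big)\le C\eps\,|B_1\cap\{|x_3|\le2\eps\}|\le C\eps^2.$$
By \eqref{ell} again, $\int_{\{|x'|<1/4\}}(\partial_3\chi)_-\le C\eps^2$. On each vertical line $\chi$ goes from $0$ to $1$. By the area formula, the values which it takes more than once have measure at most $2\int(\partial_3\chi)_-\,dx_3$. This proves \eqref{agree}.

\emph{Step 3: Linearization.} Consider a sequence of such configurations with $\eps_k\to0$, and let $v_k^\pm=g_k^\pm/\eps_k$. Fix a backward parabolic cylinder in $Q$, and let $M=\sup v_k^+$ and $m=\inf v_k^-$ on it. By \eqref{agree}, for large $k$ one of the nonnegative Pucci supersolutions $M-v_k^+$ and $v_k^--m$ is at least $(M-m)/2$ on a third of the lower subcylinder. By the weak Harnack inequality, $M-m$ decreases by a fixed factor when the radius of the cylinder is divided by $4$.

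This can be iterated any fixed number of times when $k$ is large. Hence a subsequence of $v_k^+$ and of $v_k^-$ converges uniformly on $B'_{1/8}\times(-\frac14,0]$ to one continuous function $v$, with $|v|\le1$ and $v(0,0)=0$. By the stability of viscosity solutions, $v$ solves a constant coefficient parabolic equation. Therefore
$$|\nabla v(0,0)|\le C,\qquad|v(x',t)-\nabla v(0,0)\cdot x'|\le C\theta^2\quad\text{on }B'_\theta\times[-\theta^2,0].$$
We fix $\theta$ with $C\theta\le1/4$. The set $K'_t$ lies below $g^+$ and $L'_t$ lies above $g^-$. So for large $k$ the set $U$ is $\eps_k/2$-flat at $(0,\theta)$ in the direction of $(-\eps_k\nabla v(0,0),1)$. The lemma follows by contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:eps}]
Let $x\in U_k\cap B_{R-1}$ with $|u_k(x)|\le T-1$. Then $U_k$ is $2\eps_k$-flat at $(x,1)$ in the direction $e_3$. Iterating Lemma \ref{l:improve}, we find $\alpha\in(0,1)$ and a unit vector $\nu(x)$, with $|\nu(x)-e_3|\le C\eps_k$, such that $U_k$ is $C\eps_k\rho^\alpha$-flat at $(x,\rho)$ in the direction $\nu(x)$ for every $\rho\le1$. In particular, for two nearby such points $x,y$ with $u_k(y)\le u_k(x)$,
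$$|(y-x)\cdot\nu(x)|\le C\eps_k\big(|y-x|+|u_k(y)-u_k(x)|^{1/2}\big)^{1+\alpha}.$$
Hence the sets $U_k\cap\{u_k=t\}$ are the graphs of a function $g_k$ whose parabolic $C^{1,\alpha}$ norm is at most $C\eps_k$ over $B'_{R-2}$. By (V1) and (V2), $g_k$ is a viscosity solution of the first equation in \eqref{graph}. We may regard it as a linear equation with H\"older continuous coefficients. Schauder theory then shows that $g_k$ is smooth and tends to $0$ with all its derivatives.
\end{proof}

\end{document}
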